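\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage{booktabs,array}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
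\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\DR}{DR}

\begin{document}

\title[Infinitesimal Torelli for hypersurface sections]{The infinitesimal Torelli theorem for hypersurface sections of degree at least four of an arbitrary variety}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Griffiths proved the infinitesimal Torelli theorem for smooth hypersurfaces of degree at least four in projective space. We show that projective space can be replaced by an arbitrary smooth projective variety $Y\subset\PP^N$, with the same bound: every smooth section of $Y$ by a hypersurface of degree at least four has injective infinitesimal period map. The bound is independent of $Y$ and of its dimension, and the cubic surface shows that it is optimal. This makes Green's theorem on sufficiently ample divisors uniform and sharp, and it shows that among hypersurface sections the failure of Torelli seen on Gushel--Mukai threefolds is confined to degrees at most three. From degree five on, $Y$ may have arbitrary singularities away from the section. We also treat cubic sections with ample adjoint class, complete intersections, cyclic covers, and the invariant deformations of double covers. The proof uses no Jacobian ring. It writes the transpose of the infinitesimal period map as a restriction to the diagonal, and applies logarithmic vanishing on a two-step blow-up of $Y\times Y$.
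\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Torelli problems and hypersurface sections}
Let $X$ be a smooth projective variety of dimension $n\ge1$. The first-order variation of the Hodge structure on $H^n(X,\CC)$ is recorded by the infinitesimal period map
\[
d\cP\colon H^1(X,T_X)\longrightarrow\bigoplus_{p+q=n}\Hom\bigl(H^q(X,\Omega_X^p),H^{q+1}(X,\Omega_X^{p-1})\bigr),
\]
given by cup product and contraction. The \emph{infinitesimal Torelli theorem} for $X$ is the assertion that $d\cP$ is injective. Among curves it fails exactly for the hyperelliptic ones of genus at least three.

In higher dimension many of the familiar failures are hypersurface sections of small degree. Cubic surfaces and even-dimensional intersections of two quadrics have moduli but no periods. An ordinary Gushel--Mukai threefold is a quadric section of the quintic del Pezzo fourfold, and Debarre, Iliev and Manivel found that $\Ker(d\cP)$ has dimension two \cite{DIM12}. Lin, Zhang and Zhang \cite{LZZ25} computed the kernel for special Gushel--Mukai and special Verra threefolds, which are quadric sections of cones: it consists of the deformations that are anti-invariant under the covering involution. They also showed that it vanishes for ordinary Verra threefolds. These computations use the particular geometry of each ambient variety, and they raise a general question.

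\begin{question}\label{q:main}
For which $d$ is there a smooth projective variety $Y\subset\PP^N$ with a smooth section of degree $d$ that violates the infinitesimal Torelli theorem?
\end{question}

When $Y$ is a projective space, Griffiths showed that the only exception is the cubic surface \cite{Gri69}. Complete intersections in projective space were treated by Peters \cite{Pet75}, Usui \cite{Usu76} and finally Flenner \cite{Fle86}. For an arbitrary $Y$, Green \cite{Gre85} proved the theorem for divisors that are \emph{sufficiently ample}, with an unspecified threshold depending on $Y$; see also \cite{RZ17}. Effective statements in this direction go back to Ein and Lazarsfeld \cite[Section~3]{EL93} and, for abelian covers, to Pardini \cite{Par98}. Their bounds involve the canonical class and grow with the dimension. More precise results are available for particular ambient spaces, such as homogeneous varieties \cite{Kon86}, simple abelian varieties \cite{Blo19} and toric varieties \cite{Gie26}. To our knowledge, it was not known whether the set of degrees in Question~\ref{q:main} is finite.

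\subsection{Main results}
We show that this set has largest element three.

\begin{theorem}[Theorems~\ref{thm:five} and~\ref{thm:four}]\label{thm:main1}
Let $Y\subset\PP^N$ be a smooth projective variety of dimension at least two, and let $X\in|\cO_Y(d)|$ be a smooth divisor with $d\ge4$. Then $X$ satisfies the infinitesimal Torelli theorem.
\end{theorem}

Nothing is assumed about the canonical class, the Picard group or the equations of $Y$. In particular $X$ may be a Fano variety of large index, with no holomorphic forms. The theorem applies to every smooth member of the linear system and to the whole of $H^1(X,T_X)$, including the deformations that do not keep $X$ inside $Y$. Cubic surfaces show that four cannot be replaced by three.

With slightly more positivity, the smoothness of $Y$ is not needed.

\begin{theorem}[Theorem~\ref{thm:five}]\label{thm:main2}
Let $Y\subset\PP^N$ be any projective variety of dimension at least two, and let $X\subset Y$ be a smooth Cartier divisor such that $\cO_Y(X)\otimes\cO_Y(-4)$ is ample. Then $X$ satisfies the infinitesimal Torelli theorem.
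\end{theorem}

Thus one equation of degree at least five forces the theorem for a smooth complete intersection in any projective variety, whatever the other equations are. Taking for $Y$ a cone, we also obtain it for cyclic covers of degree at least five (Corollary~\ref{cor:ci}).

In degree three we have a partial result. It covers, for instance, every $Y$ of dimension at least three with nef canonical class.

\begin{theorem}[Theorem~\ref{thm:three}]\label{thm:main3}
Let $Y\subset\PP^N$ be a smooth projective variety of dimension at least three, and let $X\in|\cO_Y(3)|$ be smooth. If $K_Y+X$ is ample, then $X$ satisfies the infinitesimal Torelli theorem.
\end{theorem}

We do not decide whether cubic surfaces are the only exceptions in degree three; see Section~\ref{ss:compare}.

Finally we consider double covers. The main Hodge-theoretic result of \cite{LZZ25} is that the invariant deformations of two particular families of double covers are detected by periods. Over an arbitrary base this holds as soon as the branch divisor has degree at least six.

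\begin{theorem}[Theorem~\ref{thm:double}]\label{thm:main4}
Let $Y\subset\PP^N$ be a smooth projective variety of dimension at least two, and let $X\to Y$ be the double cover defined by $\cO_Y(\ell)$ and a smooth divisor $S\in|\cO_Y(2\ell)|$, where $\ell\ge3$. Then $d\cP$ is injective on the invariant part $H^1(Y,T_Y(-\log S))$ of $H^1(X,T_X)$, and
\[
\Ker(d\cP)\subset H^1\bigl(Y,T_Y(-\ell)\bigr).
\]
\end{theorem}

This bound is also optimal, since the statement fails for the double plane branched along a quartic.

\subsection{Outline of the proof}
The methods of Griffiths, Green and Flenner represent Hodge classes by sections of line bundles and then study the multiplication of these sections. This takes a chain of vanishing statements whose length grows with the dimension. We keep all the Hodge summands together instead.

By the K\"unneth formula and Serre duality, the transpose of $d\cP$ is a component of a natural restriction map
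\[
H^{n-1}\bigl(X\times X,\Omega^{n+1}_{X\times X}\bigr)\longrightarrow H^{n-1}\bigl(X,\Omega^1_X\otimes\omega_X\bigr).
\]
This is the transpose of Bloch's semiregularity map \cite{Blo72} for the diagonal of $X$. We compose it with the double residue from $Y\times Y$ along $X\times Y$ and $Y\times X$. The Torelli theorem then follows from the vanishing of a single group $H^n(Y\times Y,\cK)$, where $\cK$ is a sheaf of logarithmic $(n+3)$-forms. The total degree $2n+3$ exceeds $\dim(Y\times Y)$, so we are in the range of Akizuki--Nakano vanishing.

To exploit this, we blow up the diagonal of $X$ and then the diagonal of $Y$, with exceptional divisors $E$ and $F$. The sheaf $\cK$ is the direct image of the logarithmic forms twisted by $-2E-2F$. \emph{These coefficients do not depend on the dimension}, and this is the source of the uniform bound. The required positivity comes from the fact that the diagonal of $Y$ is cut out by bilinear forms. When $d\ge5$, the logarithmic vanishing theorem for $\QQ$-divisors finishes the proof. When $d=4$, it leaves one obstruction, dual to $H^1(Y,\wedge^2T_Y(-4))$. We show that this group vanishes for every $Y$ other than $\PP^3$, using the map that sends two points of $Y$ to their secant line. The same map handles cubic sections.

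Vanishing theorems along the diagonal are a familiar tool for multiplication maps and Gaussian maps of line bundles \cite{Gre85,Wah90,BEL91}, and we borrow this idea. What is different here is that we apply them to logarithmic forms of intermediate degree and to higher cohomology.

\subsection{Organization}
Section~\ref{sec:log} contains a local computation on blow-ups and the two vanishing theorems that we use. Section~\ref{sec:diagonal} relates the period map to the diagonal. Section~\ref{sec:sections} proves Theorems~\ref{thm:main1}, \ref{thm:main2} and~\ref{thm:main3}. Section~\ref{sec:double} proves Theorem~\ref{thm:main4} and compares the results with the examples of low degree. Varieties are integral and defined over $\CC$.

\section{Logarithmic forms, blow-ups and vanishing}\label{sec:log}

\subsection{Logarithmic forms on a blow-up}\label{ss:blowup}
Let $V$ be a smooth variety, $\Sigma\subset V$ a reduced simple normal crossing divisor, and $Z\subsetneq V$ a smooth closed subvariety. Assume that near each point of $Z$ there are coordinates
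\[
x_1,\dots,x_a,\quad v_1,\dots,v_b,\quad w_1,\dots,w_c
\]
such that $Z=\{x=v=0\}$, and $\Sigma$ is the union of all the divisors $\{x_i=0\}$ and some of the divisors $\{w_j=0\}$. Put $r=a+c$. The bundle $\Omega^1_V(\log\Sigma)$ has a local basis
\[
dv_1,\dots,dv_b,\ \theta_1,\dots,\theta_r,
\]
where each $\theta$ is of the form $dx_i/x_i$, $dw_j/w_j$ or $dw_j$.

Let $\cN\subset\Omega^1_V(\log\Sigma)|_Z$ be the image of the conormal bundle of $Z$. Since $dx_i=x_i\cdot dx_i/x_i$ restricts to zero, $\cN$ is the subbundle spanned by the $dv_i$. Let $\cR$ be the quotient, which has rank $r$. A basis monomial of degree $r+s$ contains at least $s$ factors $dv_i$. For $0\le s\le b$, the natural filtration of the exterior power therefore gives a surjection
\begin{equation}\label{eq:lambda}
\lambda_s\colon\Omega^{r+s}_V(\log\Sigma)\longrightarrow\wedge^s\cN\otimes\det\cR .
\end{equation}
It restricts to $Z$ the coefficients of the monomials with exactly $s$ factors $dv_i$, and kills the other monomials.

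\begin{lemma}\label{lem:blowup}
Let $\mu\colon V'\to V$ be the blow-up of $Z$, with exceptional divisor $E$, and let $\Sigma'$ be the sum of $E$ and the strict transform of $\Sigma$. Then
\begin{align*}
R\mu_*\bigl(\Omega^{r+s}_{V'}(\log\Sigma')(-sE)\bigr)&=\Omega^{r+s}_V(\log\Sigma)&&(1\le s\le b),\\
R\mu_*\bigl(\Omega^{r+s}_{V'}(\log\Sigma')(-(s+1)E)\bigr)&=\Ker(\lambda_s)&&(0\le s\le b).
\end{align*}
\end{lemma}

\begin{proof}
The assertions are local on $V$. We claim that, inside the meromorphic forms,
\begin{equation}\label{eq:split}
\Omega^1_{V'}(\log\Sigma')=\bigoplus_{i=1}^b\cO_{V'}(E)\,dv_i\ \oplus\ \bigoplus_{j=1}^r\cO_{V'}\,\theta_j .
\end{equation}
In a standard chart of the blow-up, $E$ is defined by one of the coordinates $x_i$ or $v_i$, which we call $t$. The left side of \eqref{eq:split} is generated there by the forms $dw_j$ or $dw_j/w_j$ together with
\[
\frac{dt}{t},\qquad\frac{dx_i}{x_i}-\frac{dt}{t},\qquad d\Bigl(\frac{v_i}{t}\Bigr)=\frac{dv_i}{t}-\frac{v_i}{t}\cdot\frac{dt}{t}.
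\]
As $dt/t$ is itself one of the forms $dx_i/x_i$ or $dv_i/t$, this proves the claim.

Taking exterior powers, we see that $\Omega^{r+s}_{V'}(\log\Sigma')(-kE)$ is a direct sum of line bundles indexed by the basis monomials. A monomial with $s'$ factors $dv_i$ contributes $\cO_{V'}((s'-k)E)$, and $s\le s'\le b$. Now $R\mu_*\cO_{V'}(-E)=\cI_Z$, and $R\mu_*\cO_{V'}(jE)=\cO_V$ for $0\le j\le a+b-1$. For $k=s\ge1$, every summand has direct image $\cO_V$. For $k=s+1$, the summands with $s'=s$ have direct image $\cI_Z$ and the others have direct image $\cO_V$.
\end{proof}

\subsection{Two vanishing theorems}
In this subsection $W$ is a smooth projective variety and $\Sigma\subset W$ is a reduced simple normal crossing divisor. Our main tool is the logarithmic Akizuki--Nakano theorem for $\QQ$-divisors, which goes back to Esnault and Viehweg \cite[Section~6]{EV92}.

\begin{theorem}[{\cite[Theorem~2.1.1]{AMPW18}}]\label{thm:AN}
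Let $M$ be an integral divisor on $W$, and let $\Theta$ be a $\QQ$-divisor with $0\le\Theta\le\Sigma$ such that $M+\Theta$ is ample. Then
\[
H^q\bigl(W,\Omega^p_W(\log\Sigma)(M)\bigr)=0\qquad\text{for }p+q>\dim W.
\]
In particular, this holds for $M=\lfloor\Lambda\rfloor$ whenever $\Lambda$ is an ample $\QQ$-divisor supported on $\Sigma$.
\end{theorem}

In the notation of \cite{AMPW18}, one takes $A=M+\Theta$ and $G=\lceil\Theta\rceil$, so that $\lceil A\rceil-G=M$.

In degrees three and four we also need a version for semiample line bundles. It is a standard consequence of Saito's theory, and we include the deduction.

\begin{proposition}\label{prop:Saito}
Let $\varphi\colon W\to Z$ be a morphism to a smooth projective variety, and let $L$ be an ample line bundle on $Z$. Put $U=W\setminus\Sigma$, and suppose that $\dim(U\times_ZU)\le\dim W+\delta$. Then
\[
H^q\bigl(W,\Omega^p_W(\log\Sigma)(-\Sigma)\otimes\varphi^*L\bigr)=0\qquad\text{for }p+q>\dim W+\delta.
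\]
\end{proposition}

\begin{proof}
Put $w=\dim W$, let $j\colon U\to W$ be the inclusion, and consider the mixed Hodge module $K=j_!\QQ^H_U[w]$. We use three facts.
\begin{enumerate}[label=(\alph*)]
\item $\gr^F_{-p}\DR(K)\simeq\Omega^p_W(\log\Sigma)(-\Sigma)[w-p]$ \cite[Section~3]{Sai90}.
\item The functor $\gr^F_{-p}\DR$ commutes with projective direct images \cite[2.3.7]{Sai88}.
\item For a mixed Hodge module $K'$ on $Z$, one has $\mathbb{H}^i(Z,\gr^F_{-p}\DR(K')\otimes L)=0$ for $i>0$ \cite[Proposition~2.33]{Sai90}.
\end{enumerate}
The $i$-th stalk cohomology of $\varphi_*K$ at $z$ is $H_c^{i+w}(U\cap\varphi^{-1}(z),\QQ)$. It vanishes unless this fibre has dimension $k$ with $2k\ge i+w$. By hypothesis, the points over which the fibre has dimension $k$ form a set of dimension at most $w+\delta-2k$. So the $i$-th cohomology sheaf has support of dimension at most $\delta-i$, which means that $\varphi_*K$ has no perverse cohomology in degrees above $\delta$. By (c), $\mathbb{H}^i(Z,\gr^F_{-p}\DR(\varphi_*K)\otimes L)=0$ for $i>\delta$. By (a) and (b), this is the group in the statement, with $i=p+q-w$.
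\end{proof}

\section{The period map and the diagonal}\label{sec:diagonal}

Throughout this section, $Y$ is a smooth \emph{quasi-projective} variety of dimension $m=n+1\ge2$, and $X\subset Y$ is a smooth projective prime divisor. We write $\Delta_X\subset\Delta_Y\subset Y\times Y$ for the two diagonals, and put
\[
D=X\times Y+Y\times X.
\]
Local coordinates $f,z_1,\dots,z_n$ on $Y$ with $X=\{f=0\}$ give coordinates $(f_1,z)$ and $(f_2,z')$ on the two factors. Near $\Delta_X$ we use the coordinates
\begin{equation}\label{eq:coords}
f_1,\quad f_2,\quad v_i=z_i-z_i',\quad w_i=z_i'\qquad(1\le i\le n).
\end{equation}
In these coordinates $\Delta_X=\{f_1=f_2=0,\ v=0\}$ and $\Delta_Y=\{f_1=f_2,\ v=0\}$.

\subsection{Reduction to the diagonal}
Identify $X$ with $\Delta_X$, and define
\[
\rho\colon\Omega^{n+1}_{X\times X}\longrightarrow\mathcal{H}om(T_X,\omega_X)=\Omega^1_X\otimes\omega_X,\qquad\rho(\alpha\boxtimes\beta)(u)=(u\lrcorner\,\alpha)\wedge\beta.
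\]
In other words, we contract with the vector $(u,0)$ and pull back to the diagonal. Composing $\rho$ with the double residue along the two components of $D$ gives
\[
\tau\colon\Omega^{n+3}_{Y\times Y}(\log D)\longrightarrow\Omega^{n+1}_{X\times X}\longrightarrow\Omega^1_X\otimes\omega_X.
\]
In the coordinates \eqref{eq:coords},
\begin{equation}\label{eq:tau}
\tau\Bigl(dv_i\wedge\frac{df_1}{f_1}\wedge\frac{df_2}{f_2}\wedge dw_1\wedge\dots\wedge dw_n\Bigr)=\pm\,dz_i\otimes dz_1\wedge\dots\wedge dz_n.
\end{equation}
Every other basis monomial contains at least two factors $dv_i$ and is killed by $\tau$. So, up to sign, $\tau$ is the map $\lambda_1$ of \eqref{eq:lambda} for the centre $\Delta_X$ in the pair $(Y\times Y,D)$.

\begin{proposition}\label{prop:criterion}
Assume that the normal bundle $N_{X/Y}$ is ample and that
\begin{equation}\label{eq:surj}
\tau\colon H^{n-1}\bigl(Y\times Y,\Omega^{n+3}_{Y\times Y}(\log D)\bigr)\longrightarrow H^{n-1}\bigl(X,\Omega^1_X\otimes\omega_X\bigr)
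\end{equation}
is surjective. Then $X$ satisfies the infinitesimal Torelli theorem.
\end{proposition}

\begin{proof}
Put $\cA^p=\Omega^p_Y(\log X)|_X$. There are exact sequences
\[
0\longrightarrow\Omega^{p+1}_X\longrightarrow\cA^{p+1}\xrightarrow{\ \res\ }\Omega^p_X\longrightarrow0.
\]
For $p=0$ this is the Atiyah extension of $N_{X/Y}$, and the others are its exterior powers. The connecting maps are therefore nonzero multiples of the cup product with $c_1(N_{X/Y})$. By the hard Lefschetz theorem, this product is injective on $H^k(X,\CC)$ for $k<n$. Hence
\begin{equation}\label{eq:reszero}
\res\colon H^q(X,\cA^{p+1})\longrightarrow H^q(X,\Omega^p_X)\quad\text{is zero for }p+q<n.
\end{equation}

The double residue factors through the restriction of $\Omega^{n+3}_{Y\times Y}(\log D)$ to $X\times X$. This restriction is the sum of the bundles $\cA^{p+1}\boxtimes\cA^{p'+1}$ with $p+p'=n+1$, and the double residue acts on them by $\pm\res\boxtimes\res$. By the K\"unneth formula and the surjectivity of \eqref{eq:surj}, the space $H^{n-1}(X,\Omega^1_X\otimes\omega_X)$ is spanned by classes $\rho(\alpha\boxtimes\beta)$, where
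\[
\alpha\in H^q(X,\Omega^p_X),\qquad\beta\in H^{q'}(X,\Omega^{p'}_X),\qquad p+p'=n+1,\qquad q+q'=n-1,
\]
and both $\alpha$ and $\beta$ are nonzero residues. By \eqref{eq:reszero}, both $p+q$ and $p'+q'$ are at least $n$. Their sum is $2n$, so both are equal to $n$.

Serre duality identifies $H^1(X,T_X)$ with the dual of $H^{n-1}(X,\Omega^1_X\otimes\omega_X)$, and by the definition of $\rho$,
\[
\bigl\langle\xi,\rho(\alpha\boxtimes\beta)\bigr\rangle=\pm\int_Xd\cP(\xi)(\alpha)\cup\beta .
\]
If $d\cP(\xi)=0$, then $\xi$ annihilates a spanning set, so $\xi=0$.
\end{proof}

\subsection{Blowing up the two diagonals}\label{ss:W}
Let $\pi_1\colon W_1\to Y\times Y$ be the blow-up of $\Delta_X$. Denote its exceptional divisor by $E$, and the strict transforms of $X\times Y$, $Y\times X$ and $\Delta_Y$ by $D_1$, $D_2$ and $\widetilde\Delta$. The intersection $\widetilde\Delta\cap E$ lies in the charts with coordinates
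\[
f_2,\quad f_1/f_2,\quad v_i/f_2,\quad w_i.
\]
There $E=\{f_2=0\}$, $D_1=\{f_1/f_2=0\}$, the divisor $D_2$ is absent, and
\[
\widetilde\Delta=\bigl\{(f_1-f_2)/f_2=0,\ v/f_2=0\bigr\}.
\]
We read off the following. The variety $\widetilde\Delta$ maps isomorphically to $Y$. It is disjoint from $D_1$ and $D_2$, and it meets $E$ transversally along $X$. Moreover $\cI_{\Delta_Y}\cdot\cO_{W_1}=\cI_{\widetilde\Delta}(-E)$. Hence, for the centre $\widetilde\Delta$ in the pair $(W_1,D_1+D_2+E)$, the bundles of Section~\ref{ss:blowup} are
\begin{equation}\label{eq:NR}
\cN=\Omega^1_Y(X),\qquad\cR=\Omega^1_Y(\log X),\qquad\text{and}\qquad\cO(E)|_{\widetilde\Delta}=\cO_Y(X).
\end{equation}

Let $\pi_2\colon W\to W_1$ be the blow-up of $\widetilde\Delta$, with exceptional divisor $F$, and put $\pi=\pi_1\circ\pi_2$. The strict transforms of $D_1$, $D_2$ and $E$ equal their pullbacks, and we keep the same names for them. The divisor
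\[
\Sigma=D_1+D_2+E+F
\]
has simple normal crossings, and
\begin{equation}\label{eq:pullbacks}
\pi^*D=D_1+D_2+2E,\qquad\cI_{\Delta_Y}\cdot\cO_W=\cO_W(-E-F).
\end{equation}
Since $n+3=m+2$, the sheaves of interest are
\[
\cF_{a,b}=\Omega^{m+2}_W(\log\Sigma)(-aE-bF).
\]

\begin{proposition}\label{prop:push}
We have
\begin{enumerate}[label=\textup{(\arabic*)}]
\item $R\pi_*\cF_{1,2}=\Omega^{m+2}_{Y\times Y}(\log D)$;
\item $R\pi_*\cF_{2,2}=\Ker(\tau)$;
\item $R\pi_*(\cF_{2,2}/\cF_{2,3})=\Omega^2_Y\otimes\omega_Y(X)$, viewed as a sheaf on $\Delta_Y$.
\end{enumerate}
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:blowup} to $\pi_2$, with $r=m$ and $s=2$. By the projection formula,
\[
R\pi_{2*}\cF_{a,2}=\Omega^{m+2}_{W_1}\bigl(\log(D_1+D_2+E)\bigr)(-aE).
\]
Now apply the lemma to $\pi_1$, with $r=n+2$ and $s=1$. As $\lambda_1=\pm\tau$, we obtain (1) and (2).

The second formula of the lemma, applied to $\pi_2$, gives
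\[
R\pi_{2*}(\cF_{2,2}/\cF_{2,3})=\wedge^2\cN\otimes\det\cR\otimes\cO(-2E)|_{\widetilde\Delta}.
\]
By \eqref{eq:NR}, this is $\Omega^2_Y(2X)\otimes\omega_Y(X)\otimes\cO_Y(-2X)$. Since $\pi_1$ maps $\widetilde\Delta$ isomorphically onto $\Delta_Y$, we obtain (3).
\end{proof}

\begin{corollary}\label{cor:criterion}
Assume that $Y$ is projective and $X$ is ample. If
\[
H^{m-1}(W,\cF_{2,3})=0\qquad\text{and}\qquad H^{m-1}\bigl(Y,\Omega^2_Y\otimes\omega_Y(X)\bigr)=0,
\]
then $X$ satisfies the infinitesimal Torelli theorem.
\end{corollary}

\begin{proof}
By Proposition~\ref{prop:push}(3), the hypotheses give $H^n(W,\cF_{2,2})=0$. By (2), this says that $H^n(Y\times Y,\Ker\tau)=0$. So \eqref{eq:surj} is surjective, and Proposition~\ref{prop:criterion} applies.
\end{proof}

\section{Hypersurface sections}\label{sec:sections}

Let $Y\subset\PP^N$ be a projective variety of dimension $m\ge2$, with hyperplane class $A$. Ample divisors on $Y$ are connected, so smooth ones are irreducible. On any variety mapping to $Y\times Y$, we write $H$ for the pullback of the class of $\cO(1,1)$. The only property of the embedding that we need at first is that
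\begin{equation}\label{eq:gg}
\cI_{\Delta_Y}\otimes\cO(1,1)\ \text{ is globally generated},
\end{equation}
namely by the forms $x_iy_j-x_jy_i$.

\subsection{Sections of degree at least five}

\begin{theorem}\label{thm:five}
Let $Y\subset\PP^N$ be a projective variety of dimension $m\ge2$, and let $X\subset Y$ be a smooth Cartier divisor such that $X-4A$ is ample. Then the infinitesimal period map of $X$ is injective.
\end{theorem}

\begin{proof}
Since $X$ is smooth and Cartier, it lies in the smooth locus $Y^\circ$ of $Y$. Let $W^\circ\to Y^\circ\times Y^\circ$ be the two-step blow-up of Section~\ref{ss:W} for the pair $(Y^\circ,X)$. If $Y$ is smooth, Step~1 below only introduces notation, with $W=W^\circ$, $G=0$ and $\Gamma=E+F$.

\emph{Step 1: a compactification of $W^\circ$.} Choose a resolution $Y'\to Y$ by blow-ups with centres lying over the singular locus, and let $W'$ be the two-step blow-up for $(Y',X)$. It is smooth and projective, and contains $W^\circ$ as an open subset. By \eqref{eq:pullbacks}, the ideal $\cI_{\Delta_Y}\cdot\cO_{W'}$ is the product of $\cO_{W'}(-E-F)$ and an ideal that is trivial on $W^\circ$. We principalize the product of the latter ideal and the ideal of $W'\setminus W^\circ$, by blowing up smooth centres that lie outside $W^\circ$ and have normal crossings with the boundary \cite[Chapter~3]{Kol07}.

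We obtain a smooth projective variety $W$ and a birational morphism $\pi\colon W\to Y\times Y$, with $\pi^{-1}(Y^\circ\times Y^\circ)=W^\circ$, such that:
\begin{enumerate}[label=(\alph*)]
\item $G=W\setminus W^\circ$ is a divisor, and $\Sigma=D_1+D_2+E+F+G$ has simple normal crossings, where $D_1,D_2,E,F$ now denote closures in $W$;
\item $\cI_{\Delta_Y}\cdot\cO_W=\cO_W(-\Gamma)$ for a divisor $\Gamma$ that agrees with $E+F$ on $W^\circ$;
\item there is a $\pi$-ample divisor $P$ supported on $E+F+G$.
\end{enumerate}
Property (c) holds because $\pi$ is a composition of blow-ups whose exceptional divisors pull back to divisors supported on $E+F+G$. By \eqref{eq:gg}, the class $H-\Gamma$ is nef.

\emph{Step 2: an ample divisor on the boundary.} For small rational numbers $\eta,\varepsilon>0$, put
\[
\Lambda=\bigl(\tfrac12-\eta\bigr)\,\pi^*D-(2-\eta)\,\Gamma+\varepsilon P.
\]
This $\QQ$-divisor is supported on $\Sigma$. Fix $\eta<\frac12$ so small that
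\[
B=\bigl(\tfrac12-\eta\bigr)X-(2-\eta)A=\tfrac12(X-4A)-\eta(X-A)
\]
is ample. Then
\[
\Lambda\equiv(2-\eta)(H-\Gamma)+\bigl(\pi^*(\mathrm{pr}_1^*B+\mathrm{pr}_2^*B)+\varepsilon P\bigr).
\]
The first term is nef and the second is ample for small $\varepsilon$, so $\Lambda$ is ample.

By \eqref{eq:pullbacks}, the coefficients of $\Lambda-\varepsilon P$ along $D_i$, $E$ and $F$ are
\[
\tfrac12-\eta,\qquad-1-\eta,\qquad-2+\eta .
\]
So for small $\varepsilon$ we have $\lfloor\Lambda\rfloor=-2E-2F+G'$, where $G'$ is supported on $G$.

\emph{Step 3: conclusion.} Put
\[
\cG=\Omega^{m+2}_W(\log\Sigma)(-E-2F+G').
\]
Since $(m+2)+n=2m+1>\dim W$, Theorem~\ref{thm:AN} gives $H^n(W,\cG(-E))=0$. Hence
\[
H^{n-1}(W,\cG)\longrightarrow H^{n-1}(E,\cG|_E)
\]
is surjective. As $E\subset W^\circ$, this map factors through $H^{n-1}(W^\circ,\cG)$. On $W^\circ$ we have $\cG=\cF_{1,2}$ and $\cG(-E)=\cF_{2,2}$. By Proposition~\ref{prop:push}(1) and~(2), the map $H^{n-1}(W^\circ,\cG)\to H^{n-1}(E,\cG|_E)$ is therefore the map \eqref{eq:surj} for the pair $(Y^\circ,X)$. It is surjective, and we conclude by Proposition~\ref{prop:criterion}.
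\end{proof}

\subsection{Quartic sections}\label{ss:four}
In this subsection and the next, $Y$ is smooth and $W$ is the variety of Section~\ref{ss:W}. Fix an integer $k\ge1$ such that
\[
P=-(kE+F)
\]
is $\pi$-ample. The forms $x_iy_j-x_jy_i$ are the Pl\"ucker coordinates of the line joining $x$ and $y$. They define a morphism
\[
\sigma\colon\mathrm{Bl}_{\Delta_Y}(Y\times Y)\longrightarrow\GG
\]
to the Grassmannian of lines in $\PP^N$. It sends a pair of distinct points to their secant line, and a tangent direction to the corresponding tangent line. By \eqref{eq:pullbacks} it induces a morphism $W\to\GG$, also denoted by $\sigma$, with
\begin{equation}\label{eq:sigma}
\sigma^*\cO_\GG(1)=\cO_W(H-E-F).
\end{equation}

We first dispose of the second group in Corollary~\ref{cor:criterion}. This statement does not involve $X$.

\begin{proposition}\label{prop:bivector}
Let $Y\subset\PP^N$ be smooth of dimension $m\ge2$. Unless $Y$ is a linear subspace of dimension three,
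\[
H^{m-1}\bigl(Y,\Omega^2_Y\otimes\omega_Y(4)\bigr)=0,\qquad\text{or equivalently}\qquad H^1\bigl(Y,\wedge^2T_Y(-4)\bigr)=0.
\]
\end{proposition}

\begin{proof}
If $Y$ is a linear subspace, the group is $H^{m-1}(\PP^m,\Omega^2(3-m))$, which vanishes for $m\ne3$ by Bott's formula. Assume that $Y$ is not linear.

Let $\mu\colon V\to Y\times Y$ be the blow-up of $\Delta_Y$, with exceptional divisor $F_0$. Lemma~\ref{lem:blowup}, with empty boundary, $r=m$ and $s=2$, gives an exact sequence
\[
0\longrightarrow\mu_*\bigl(\Omega^{m+2}_V(\log F_0)(-3F_0)\bigr)\longrightarrow\Omega^{m+2}_{Y\times Y}\longrightarrow\Omega^2_Y\otimes\omega_Y\longrightarrow0,
\]
and shows that the higher direct images of the sheaf on the left vanish. Twist by $\cO(2,2)$. The group $H^{m-1}(Y\times Y,\Omega^{m+2}(2,2))$ is zero by the Akizuki--Nakano theorem. Since $\cO_V(2H-2F_0)=\sigma^*\cO_\GG(2)$, it remains to show that
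\begin{equation}\label{eq:needed}
H^m\bigl(V,\Omega^{m+2}_V(\log F_0)(-F_0)\otimes\sigma^*\cO_\GG(2)\bigr)=0.
\end{equation}

Put $U=V\setminus F_0=(Y\times Y)\setminus\Delta_Y$. The fibre of $U\to\GG$ over a line is finite if the line is not contained in $Y$, and has dimension two otherwise. As $Y$ is not linear, the pairs that span a line in $Y$ form a proper closed subset of $U$, of dimension at most $2m-1$. Therefore $\dim(U\times_\GG U)\le2m+1$. The total degree in \eqref{eq:needed} is $2m+2$, so Proposition~\ref{prop:Saito} applies with $\delta=1$.
\end{proof}

\begin{theorem}\label{thm:four}
Let $Y\subset\PP^N$ be smooth of dimension $m\ge2$, and let $X\in|\cO_Y(4)|$ be smooth. Then the infinitesimal period map of $X$ is injective.
\end{theorem}

\begin{proof}
If $Y$ is a linear $\PP^3$, then $X$ is a K3 surface, and contraction with its holomorphic two-form is an isomorphism $H^1(X,T_X)\simeq H^1(X,\Omega^1_X)$. In all other cases, Corollary~\ref{cor:criterion} and Proposition~\ref{prop:bivector} reduce the theorem to the vanishing of $H^{m-1}(W,\cF_{2,3})$.

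Since $\pi^*D\sim4H$, we have
\[
\Lambda:=\tfrac23\,\pi^*D-\tfrac52\,(E+F)+\varepsilon P\ \equiv\ \tfrac52\,(H-E-F)+\bigl(\tfrac16H+\varepsilon P\bigr),
\]
which is ample for small $\varepsilon>0$. The coefficients of $\Lambda-\varepsilon P$ along $D_i$, $E$ and $F$ are $\frac23$, $-\frac76$ and $-\frac52$. So $\lfloor\Lambda\rfloor=-2E-3F$, and Theorem~\ref{thm:AN} gives the required vanishing.
\end{proof}

Theorems~\ref{thm:five} and~\ref{thm:four} together prove Theorem~\ref{thm:main1}.

\subsection{Cubic sections}
In degree three the relevant divisor on $W$ is only semiample, and the argument depends on how many lines $Y$ contains.

\begin{lemma}\label{lem:cubic}
Let $Y\subset\PP^N$ be smooth of dimension $m\ge2$, and let $X\in|\cO_Y(3)|$ be smooth. If the variety of lines on $Y$ has dimension at most $2m-4$, then $H^{m-1}(W,\cF_{2,3})=0$.
\end{lemma}

\begin{proof}
Put $\Sigma'=D_1+D_2+E$. By \eqref{eq:pullbacks}, $\Sigma'\sim3H-E$, so \eqref{eq:sigma} gives
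\[
\cF_{2,3}\simeq\Omega^{m+2}_W(\log\Sigma)(-\Sigma')\otimes\sigma^*\cO_\GG(3).
\]
The divisor $\Sigma'$ restricts on $F$ to the smooth divisor $E_F=E\cap F$. Restriction to $F$, followed by the residue along $F$, gives a filtration of $\cF_{2,3}$ whose three quotients are the twists by $\sigma^*\cO_\GG(3)$ of
\[
\Omega^{m+2}_W(\log\Sigma)(-\Sigma),\qquad\Omega^{m+2}_F(\log E_F)(-E_F),\qquad\Omega^{m+1}_F(\log E_F)(-E_F).
\]

The set $U=W\setminus\Sigma$ consists of the pairs of distinct points of $Y\setminus X$, and $U'=F\setminus E_F$ consists of the tangent directions at points of $Y\setminus X$. Over a line not contained in $Y$, the fibres of $\sigma$ in $U$ and $U'$ are finite. Over a line contained in $Y$, they have dimension at most two and one, respectively. The hypothesis therefore gives
\[
\dim(U\times_\GG U)=2m=\dim W,\qquad\dim(U'\times_\GG U')=2m-1=\dim F.
\]
Proposition~\ref{prop:Saito}, applied with $\delta=0$ on $W$ and on $F$, shows that $H^{m-1}$ vanishes for each of the three quotients.
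\end{proof}

\begin{theorem}\label{thm:three}
Let $Y\subset\PP^N$ be smooth of dimension $m\ge3$, and let $X\in|\cO_Y(3)|$ be smooth. If $K_Y+X$ is ample, then the infinitesimal period map of $X$ is injective.
\end{theorem}

\begin{proof}
The group $H^{m-1}(Y,\Omega^2_Y\otimes\omega_Y(X))$ vanishes by the Akizuki--Nakano theorem. By Corollary~\ref{cor:criterion} and Lemma~\ref{lem:cubic}, it suffices to bound the dimension of the variety of lines.

Suppose that $Y$ contains an irreducible family of lines of dimension at least $2m-3$. The lines on a variety of dimension $e$ depend on at most $2e-2$ parameters, so this family covers $Y$. Its general member $C$ then has globally generated normal bundle, and
\[
2m-3\le h^0(C,N_{C/Y})=-K_Y\cdot C+m-3.
\]
Thus $(K_Y+X)\cdot C\le3-m\le0$, which contradicts ampleness.
\end{proof}

\subsection{Complete intersections and cyclic covers}

\begin{corollary}\label{cor:ci}
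Let $Y\subset\PP^N$ be a projective variety. A smooth projective variety $X$ of positive dimension satisfies the infinitesimal Torelli theorem in each of the following cases.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item $X$ has codimension $c$ in $Y$ and is cut out scheme-theoretically by $c$ hypersurfaces, one of which has degree at least five.
\item $Y$ is smooth, and $X$ has codimension $c\ge1$ in $Y$ and is cut out scheme-theoretically by $c$ hypersurfaces, all of degree at least four.
\item $X$ is the cyclic cover $y^d=g$ of $Y$, where $g$ is a form of degree $d\ge5$.
\end{enumerate}
\end{corollary}

\begin{proof}
In (1) and (2), the Zariski tangent space of $Y$ at a point of $X$ has dimension at most $\dim X+c$. So $Y$ is smooth along $X$, and the $c$ equations have independent differentials there.

(1) Intersect $Y$ with the other $c-1$ hypersurfaces. The result is smooth along $X$, and we apply Theorem~\ref{thm:five} to its reduced irreducible component containing $X$.

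(2) By (1), we may assume that all the degrees equal four. The intersection of $Y$ with $c-1$ general linear combinations of the equations is smooth along $X$, and it is smooth elsewhere by Bertini's theorem. Apply Theorem~\ref{thm:four} to it.

(3) The cover is a hypersurface section of degree $d$ of the cone over $Y$ in $\PP^{N+1}$, so Theorem~\ref{thm:five} applies.
\end{proof}

\section{Double covers}\label{sec:double}

\subsection{The invariant part of the period map}
Let $Y\subset\PP^N$ be smooth of dimension $m\ge2$, put $L=\cO_Y(\ell)$, and let $X\to Y$ be the double cover defined by $L$ and a smooth divisor $S\in|L^{2}|$. By \cite[Lemma~1.1]{Kon85}, the eigenspaces of the covering involution are
\begin{align*}
H^1(X,T_X)&=H^1\bigl(Y,T_Y(-\log S)\bigr)\oplus H^1\bigl(Y,T_Y\otimes L^{-1}\bigr),\\
H^q(X,\Omega^p_X)&=H^q(Y,\Omega^p_Y)\oplus H^q\bigl(Y,\Omega^p_Y(\log S)\otimes L^{-1}\bigr),
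\end{align*}
with the invariant summand written first. An invariant deformation acts on the anti-invariant cohomology by contraction of logarithmic vector fields with logarithmic forms.

We apply the constructions of Section~\ref{sec:diagonal} to the pair $(Y,S)$. Thus $D=S\times Y+Y\times S$, and $W$ is obtained by blowing up $\Delta_S$ and then $\Delta_Y$. The logarithmic analogue of $\rho$ is the surjection
\[
\rho'\colon\Omega^{m+1}_{Y\times Y}(\log D)\longrightarrow\Omega^1_Y(\log S)\otimes\omega_Y(S),\qquad\rho'(\alpha\boxtimes\beta)(u)=(u\lrcorner\,\alpha)\wedge\beta,
\]
where $u$ is a local section of $T_Y(-\log S)$ and the target is placed on $\Delta_Y$.

\begin{lemma}\label{lem:doublepush}
We have $R\pi_*\bigl(\Omega^{m+1}_W(\log\Sigma)(-E-2F)\bigr)=\Ker(\rho')$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:blowup} to $\pi_2$ with $s=1$. By \eqref{eq:NR}, the derived direct image on $W_1$ is the kernel of a surjection
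\[
\Omega^{m+1}_{W_1}\bigl(\log(D_1+D_2+E)\bigr)(-E)\longrightarrow\Omega^1_Y\otimes\omega_Y(S),
\]
whose target is placed on $\widetilde\Delta$. Next apply the lemma to $\pi_1$ with $s=0$. The source has derived direct image $\cK_0=\Ker(\lambda_0)$, where $\lambda_0$ restricts to $\Delta_S$ the coefficient of
\[
\frac{df_1}{f_1}\wedge\frac{df_2}{f_2}\wedge dw_1\wedge\dots\wedge dw_{m-1}.
\]
So the complex in the statement is the two-term complex $\cK_0\to\Omega^1_Y\otimes\omega_Y(S)$. Its differential agrees with $\pm\rho'$ away from $\Delta_S$, hence everywhere, since the target is locally free on $\Delta_Y$.

The map $\rho'$ sends the displayed monomial to $df/f$ times a generator of $\omega_Y(S)$. It sends every other basis monomial into $\Omega^1_Y\otimes\omega_Y(S)$, because each of them contains a factor $dv_i$. Therefore $\cK_0$ is the preimage of $\Omega^1_Y\otimes\omega_Y(S)$ under the surjection $\rho'$. The differential is thus surjective, with kernel $\Ker(\rho')$.
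\end{proof}

\begin{theorem}\label{thm:double}
If $\ell\ge3$, then $d\cP$ is injective on $H^1(Y,T_Y(-\log S))$, and $\Ker(d\cP)\subset H^1(Y,T_Y\otimes L^{-1})$.
\end{theorem}

\begin{proof}
Let $P=-(kE+F)$ be $\pi$-ample, as in Section~\ref{ss:four}. For small $\varepsilon>0$, put
\[
M=-\ell H-E-2F,\qquad\Theta=D_1+D_2+\bigl(1-(k-1)\varepsilon\bigr)E.
\]
Then $0\le\Theta\le\Sigma$. Since $D_1+D_2\sim2\ell H-2E$, we have
\[
M+\Theta\equiv\ell H-\bigl(2+(k-1)\varepsilon\bigr)E-2F=(2-\varepsilon)(H-E-F)+\varepsilon H+\bigl((\ell-2)H+\varepsilon P\bigr).
\]
The first two terms are nef and the last is ample, because $\ell\ge3$. By Theorem~\ref{thm:AN}, $H^m(W,\Omega^{m+1}_W(\log\Sigma)(M))=0$. Lemma~\ref{lem:doublepush}, twisted by $L^{-1}\boxtimes L^{-1}$, now shows that
\[
\rho'\colon H^{m-1}\bigl(Y\times Y,\Omega^{m+1}_{Y\times Y}(\log D)\otimes(L^{-1}\boxtimes L^{-1})\bigr)\longrightarrow H^{m-1}\bigl(Y,\Omega^1_Y(\log S)\otimes\omega_Y\bigr)
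\]
is surjective. Its target is Serre dual to $H^1(Y,T_Y(-\log S))$.

Theorem~\ref{thm:AN} on $Y$, with $\Theta=S$, gives $H^q(Y,\Omega^p_Y(\log S)\otimes L^{-1})=0$ for $p+q>m$. The source of $\rho'$ has total degree $2m$, so by the K\"unneth formula it is spanned by products $\alpha\boxtimes\beta$ of anti-invariant classes in $H^m(X,\CC)$. For an invariant deformation $\xi$ we have
\[
\bigl\langle\xi,\rho'(\alpha\boxtimes\beta)\bigr\rangle=\pm\int_Yd\cP(\xi)(\alpha)\cup\beta .
\]
So $d\cP(\xi)=0$ forces $\xi=0$. Finally, $\Ker(d\cP)$ is stable under the covering involution and has no invariant vectors, so it lies in the anti-invariant summand.
\end{proof}

\subsection{Comparison with the examples of low degree}\label{ss:compare}
Table~\ref{tab:degrees} summarizes the situation for smooth divisors $X\in|\cO_Y(d)|$.

\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{l>{\raggedright\arraybackslash}p{6.3cm}>{\raggedright\arraybackslash}p{5.6cm}}
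\toprule
degree & infinitesimal Torelli is proved here for & examples of failure\\
\midrule
$d\ge5$ & every projective $Y$ & none\\
$d=4$ & every smooth $Y$ & none with $Y$ smooth\\
$d=3$ & smooth $Y$ with $\dim Y\ge3$ and $K_Y+X$ ample & cubic surfaces\\
$d=2$ & --- & Gushel--Mukai and special Verra threefolds\\
\bottomrule
\end{tabular}
\caption{Hypersurface sections of $Y\subset\PP^N$, by degree.}
\label{tab:degrees}
\end{table}

Our vanishing theorems do not reach quadric sections, nor the double covers with $\ell=1$ studied in \cite{LZZ25}. Nevertheless, the group $H^{m-1}(Y,\Omega^2_Y\otimes\omega_Y(X))$ of Corollary~\ref{cor:criterion} already appears in those examples. For an ordinary Gushel--Mukai threefold it is $H^3(Y,\Omega^2_Y(-1))$, where $Y$ is the quintic del Pezzo fourfold. By \cite[Section~3]{DIM12} it has dimension two, which is the dimension of $\Ker(d\cP)$. For an ordinary Verra threefold it is dual to $H^1(\PP^2\times\PP^2,\Omega^2(1,1))$, whose vanishing is one of the steps in \cite[Section~5.2]{LZZ25}.

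In degree three, Corollary~\ref{cor:criterion} and Lemma~\ref{lem:cubic} show that a failure requires either a family of lines on $Y$ of dimension at least $2m-3$, or a nonzero class in $H^1(Y,\wedge^2T_Y(-3))$. The cubic surface is of the first kind. We leave the following open.

\begin{question}
Are cubic surfaces the only smooth cubic sections of smooth projective varieties that violate the infinitesimal Torelli theorem?
\end{question}

\end{document}
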